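\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The arclength problem for univalent functions]{The arclength problem for univalent functions and the norm of the Schwarzian multiplier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $0<r<1$, the Koebe function and its rotations are the only normalized univalent functions which maximize the length of the image of the circle $|z|=r$. This solves the arclength problem, which goes back at least to Duren's work of 1964. We also show that the Koebe function does not maximize the norm of multiplication by the Schwarzian derivative between the weighted Bergman spaces which occur in Shimorin's approach to the Brennan conjecture.
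\end{abstract}

\maketitle

\section{{\bf Introduction}}

Throughout, $\Delta$ is the open unit disk and $\mathcal S$ is the class of univalent functions in $\Delta$ with $f(0)=0$ and $f'(0)=1$. The {\em Koebe function} is $\kappa(z)=z/(1-z)^2$, and its rotations are the functions $e^{-i\theta}\kappa(e^{i\theta}z)$. For $t\in\mathbb R$ and $0<r<1$, put
$$I_t(f',r)=\int_0^{2\pi}|f'(re^{i\theta})|^t\,d\theta .$$
Thus $rI_1(f',r)$ is the length of the curve $f(\{|z|=r\})$.

How large can these means be for $f\in\mathcal S$? Their maximal exponent of growth as $r\to1$ is the {\em universal integral means spectrum} $B(t)$. Feng and MacGregor \cite{FM} proved that $B(t)=3t-1$ for $t>2/5$. The Brennan conjecture $B(-2)=1$ was recently proved in \cite{O}; a shorter proof and stronger estimates were given by Binder, Ivrii, Prause and Smirnov \cite{BIPS}. In these cases the Koebe function has the largest exponent, and one would like to know whether the exact inequality
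\begin{equation}\label{sharp}
I_t(f',r)\le I_t(\kappa',r),\qquad f\in\mathcal S,\quad 0<r<1,
\end{equation}
holds.

Baernstein \cite{Ba} proved the corresponding inequality for the means of $f$ itself, for all real $t$. For derivatives, (\ref{sharp}) is false when $0<t<1/3$, see \cite[Chapter 7]{D2}. It is true for $t=2,4,6,\dots$, by de Branges' theorem \cite{dB} and Parseval's formula. The case $t=1$ is the {\em arclength problem}. It was solved for starlike functions by Marx \cite{Ma}, and for close-to-convex functions by Duren \cite{D1} and Clunie and Duren \cite{CD}. Leung \cite{Le} treated all exponents in the latter class. For the full class $\mathcal S$ the problem has, to our knowledge, remained open; see \cite{D2,Y}. Our main result solves it.

\begin{theorem}\label{main}
Let $f\in\mathcal S$ and $0<r<1$. Then
$$\int_0^{2\pi}|f'(re^{i\theta})|\,d\theta\le\int_0^{2\pi}|\kappa'(re^{i\theta})|\,d\theta .$$
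If equality holds for one value of $r$, then $f$ is a rotation of $\kappa$.
\end{theorem}

\begin{remark}
In geometric terms, among all simply connected plane domains with given conformal radius at a point, the plane with one radial slit has the longest level curves of the Green function, at every level. The classical estimate, which combines $|zf'/f|\le(1+r)/(1-r)$ with Baernstein's theorem, is $I_1(f',r)\le2\pi(1-r)^{-2}$. Since $I_1(\kappa',r)\sim4(1-r)^{-2}$, that estimate is not sharp even in the limit $r\to1$.
\end{remark}

A different comparison with the Koebe function was introduced by Shimorin \cite{Sh}. For $\alpha>1$, let $\mathcal H_\alpha$ consist of the analytic functions in $\Delta$ with
$$\|\phi\|_\alpha^2=(\alpha-1)\iint_\Delta|\phi|^2(1-|z|^2)^{\alpha-2}\,dxdy<\infty .$$
Let $S_f=(f''/f')'-\frac12(f''/f')^2$ be the Schwarzian derivative, and consider the inequality
\begin{equation}\label{mult}
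\|S_f\phi\|_{\alpha+4}^2\le\frac{36(\alpha+1)(\alpha+3)}{\alpha(\alpha+2)}\|\phi\|_\alpha^2,\qquad\phi\in\mathcal H_\alpha .
\end{equation}
Shimorin showed that this is the exact constant for $f=\kappa$, and that a function satisfying (\ref{mult}) for all $\alpha>2$ satisfies the Brennan conjecture; see also \cite{J2}. Jin \cite{J1}, whose paper was our starting point, verified (\ref{mult}) for all $\alpha>2$ when $f$ has a quasiconformal extension with complex dilatation at most $\sqrt{5/8}$ in modulus. We show that some such restriction is necessary.

\begin{theorem}\label{second}
There exist $\alpha_0>2$ and a function $f$, univalent in a neighborhood of $\overline\Delta$, such that $(\ref{mult})$ fails for every $\alpha\in[2,\alpha_0)$.
\end{theorem}

In Section 2 we derive two nonlinear estimates for the logarithmic coefficients from an identity of Weinstein. In Section 3 we factor $f'$, reduce the length to a problem on a real interval, and prove Theorem \ref{main}. Section 4, which is independent of these, contains the proof of Theorem \ref{second}. Section 5 records what remains open.

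\section{{\bf Two estimates for the logarithmic coefficients}}

\subsection{Statement of the results}
Let $f\in\mathcal S$ and write $\log(f(z)/z)=2\sum_{n\ge1}\gamma_nz^n$. Put
$$\xi_n=n\gamma_n,\qquad\eta_n=|\xi_n|^2 .$$
For the Koebe function $\xi_n=1$ for all $n$. To a sequence $a=(a_n)$ we associate
$$F_a(z)=\exp\Big(2\sum_{n\ge1}\frac{a_n}{n}z^n\Big),\qquad U_a(z)=1+2\sum_{n\ge1}a_nz^n .$$
Then $f'=F_\xi U_\xi$. Since $\mathcal S$ is compact, for each $q>1$ we have $|\xi_n|\le C(q)q^n$ uniformly in $f$. Hence the series formed with $\xi$ or $\eta$ converge locally uniformly in $\Delta$ and depend continuously on $f$.

We write
$$P(z)=\frac{1-z}{1+z},\qquad D=zP(z)\frac d{dz},$$
so that $D\kappa=\kappa$ and $DP=-\frac12P(1-P^2)$. Define
$$w(z)=\sum_{n\ge1}\frac{1-\eta_n}{n}z^n,\qquad v=-2Dw,\qquad\chi=2w-v,\qquad\delta=1-e^{-2w}(1+v).$$
With this notation,
\begin{equation}\label{FU}
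F_\eta=\frac{e^{-2w}}{(1-z)^2},\qquad U_\eta=\frac{1+v}{P},\qquad F_\eta U_\eta=(1-\delta)\kappa' .
\end{equation}
In particular $v>-1$ on $(0,1)$, because $U_\eta>0$ there.

\begin{proposition}\label{mono}
On $(0,1)$ we have $0\le\delta<1$, and the function $\delta P^{-1}e^{P^2/2}$ is nondecreasing.
\end{proposition}

The second estimate controls the values on the negative axis.

\begin{proposition}\label{fold}
Let $0<x<1$ and $0\le\nu\le1$, and put
$$\widetilde w=(1-\nu)w(x)+\nu w(-x),\qquad\widetilde v=(1-\nu)v(x)+\nu v(-x).$$
If $1+\widetilde v\ge0$, then
$$1-e^{-2\widetilde w}(1+\widetilde v)\le\big[1+\nu(P(x)^{-4}-1)\big]\,\delta(x).$$
\end{proposition}

\subsection{Two lemmas}
We use Loewner's theorem in the following form, see \cite[Chapter 3]{D2}. The single-slit mappings are dense in $\mathcal S$. Each of them is the initial element of a family $f(z,s)$, $s\ge0$, with $e^{-s}f(\cdot,s)\in\mathcal S$ and
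$$\partial_sf=z\,\partial_zf\,\frac{1+\lambda(s)z}{1-\lambda(s)z},$$
where $\lambda$ is continuous and $|\lambda|=1$. Let $\gamma_n(s)$ be the logarithmic coefficients of $e^{-s}f(\cdot,s)$, and let
$$\omega=\omega(z,s)=\kappa^{-1}(e^{-s}\kappa(z)).$$
Then $|\omega|\le\min\{|z|,4e^{-s}|\kappa(z)|\}$ and $D\omega=-\partial_s\omega=\omega P(\omega)$.

The following identity comes from Weinstein's proof \cite{W} of de Branges' theorem. We include its derivation.

\begin{lemma}\label{wein}
If $f$ is a single-slit mapping, then, locally uniformly in $\Delta$,
$$w(z)=\int_0^\infty\sum_{n\ge1}|\gamma_n'(s)|^2\,\omega^nP(\omega)\,ds .$$
\end{lemma}

\begin{proof}
Put $c_n=\frac12+\sum_{j=1}^nj\gamma_j\lambda^{-j}$. Then $n\gamma_n=\lambda^n(c_n-c_{n-1})$, and Loewner's equation gives $\gamma_n'=\lambda^n(c_n+c_{n-1})$. So $(n|\gamma_n|^2)'=2(|c_n|^2-|c_{n-1}|^2)$. With $\Sigma=\sum_{n\ge0}|c_n|^2\omega^n$, this and the parallelogram law give
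$$\sum_{n\ge1}(n|\gamma_n|^2)'\omega^n=2(1-\omega)\Sigma-\tfrac12,\qquad
\sum_{n\ge1}(n^2|\gamma_n|^2+|\gamma_n'|^2)\omega^n=2(1+\omega)\Sigma-\tfrac12 .$$
Therefore
\begin{align*}
\frac d{ds}\sum_{n\ge1}\Big(n|\gamma_n|^2-\frac1n\Big)\omega^n
&=2(1-\omega)\Sigma-\tfrac12-P(\omega)\sum_{n\ge1}(n^2|\gamma_n|^2-1)\omega^n\\
&=P(\omega)\sum_{n\ge1}|\gamma_n'|^2\omega^n .
\end{align*}
Now integrate over $s\in(0,\infty)$. The bounds on $\xi_n$ and $\omega$ noted above justify these operations.
\end{proof}

\begin{lemma}\label{lin}
Let $f\in\mathcal S$ and $0<x<1$. The following hold, where a function without an argument is evaluated at $x$.
\begin{enumerate}
\item[(a)] $w\ge0$, $\chi\ge0$ and $v\le(1-P^2)w$.
\item[(b)] The quantity $\ell=-2Dv-2v+(1-P^2)^2\chi$ satisfies $\ell\ge0$ and $\ell+2v\ge0$.
\item[(c)] $w(-x)\le P^{-2}w$, $\ \chi(-x)\le P^{-4}\chi$, and $v-v(-x)\le(P^{-4}-1)\chi$.
\end{enumerate}
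\end{lemma}

\begin{proof}
All the inequalities are linear in the function $w$ and survive locally uniform limits. By Lemma \ref{wein} it is enough to prove them for $w=\omega^nP(\omega)$, with $n\ge1$ and $s\ge0$ fixed. Put $p=P(\omega)$ and $\tau=p^2+2np$. From $D\omega=\omega p$ and $Dp=-\frac12p(1-p^2)$ we obtain
\begin{equation}\label{gen}
\begin{gathered}
v=(1-\tau)w,\qquad\chi=(1+\tau)w,\\
-2Dv=\big[(1-\tau)^2-(1-p^2)(\tau+p^2)\big]w .
\end{gathered}
\end{equation}
At the point $x$ we have $0<\omega\le x$, so $P\le p<1$. This gives (a).

Since $(1-P^2)^2\ge(1-p^2)^2$, we get $\ell\ge\Theta(\tau)w$, where
$$\Theta(\tau)=\tau^2-p^2(1-p^2)\tau-3p^2+2p^4 .$$
Here $\tau\ge\tau_1:=p^2+2p$. The function $\Theta$ increases on $[\tau_1,\infty)$ and $\Theta(\tau_1)=p^2(1+p)^2(1+p^2)$. Thus $\ell\ge0$. Next,
$$\Theta(\tau)+2(1-\tau)=(\tau-1)^2-p^2(1-p^2)(\tau-1)+(1-p^2)(1-3p^2).$$
If $p\le\frac12$, this is at least $-\frac1{64}+\frac3{16}>0$. If $p\ge\frac12$, then $\tau_1\ge\frac54$, so the expression increases on $[\tau_1,\infty)$. Its value at $\tau_1$ is
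$$(p^3+p^2+p-1)^2+(1-p)^3(1+p)\ge0 .$$
This proves (b).

For (c), write $\omega=\omega(x,s)$ and $\omega_-=-\omega(-x,s)>0$. Since $1/\kappa(z)=z+z^{-1}-2$, we have
$$(\omega_-+\omega_-^{-1})-(\omega+\omega^{-1})=4(e^s-1)\ge0 .$$
Hence $\omega_-\le\omega$ and $1\le P(-\omega_-)\le q:=1/p\le1/P$. Applying (\ref{gen}) at $-x$, we find
\begin{align*}
|w(-x)|&\le\omega^nq=q^2w,\\
|\chi(-x)|&\le\omega^nq(q^2+2nq+1)=q^4\chi,\\
|v(-x)|&\le\omega^nq(q^2+2nq-1)=q^4\chi-2q^2w .
\end{align*}
As $v=2w-\chi$ and $q\ge1$, these imply (c).
\end{proof}

\subsection{Proof of Proposition \ref{mono}}
Put
$$N(u)=1-e^{-2u}(1+2u)=4u^2\int_0^1te^{-2ut}\,dt .$$
Then
\begin{equation}\label{split}
\delta=N(w)+e^{-2w}\chi .
\end{equation}
So $\delta\ge0$ by Lemma \ref{lin}(a), and $\delta<1$ because $v>-1$. Since $D\log(P^{-1}e^{P^2/2})=\frac12(1-P^2)^2$, it remains to show that
$$e^{2w}\big[2D\delta+(1-P^2)^2\delta\big]=\ell+(1-P^2)^2(e^{2w}-1-2w)-2v^2$$
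is nonnegative. The first two terms on the right are nonnegative. If $v<0$, then $\ell\ge2|v|\ge2v^2$ by Lemma \ref{lin}(b). If $v\ge0$, then the second term is at least $2(1-P^2)^2w^2\ge2v^2$ by Lemma \ref{lin}(a). \qed

\subsection{Proof of Proposition \ref{fold}}
Put $c=1+\nu(P^{-4}-1)$. Suppose first that $\widetilde w\le w$. By Lemma \ref{lin}(c), $\widetilde v\ge v-(c-1)\chi$. Using $1+\widetilde v\ge0$ and (\ref{split}), we get
$$e^{-2\widetilde w}(1+\widetilde v)\ge e^{-2w}(1+\widetilde v)\ge1-\delta-(c-1)e^{-2w}\chi\ge1-c\delta .$$

Suppose now that $\widetilde w>w$. By Lemma \ref{lin}(c) and the convexity of the square,
$$\widetilde w\le(1-\nu+\nu P^{-2})w\le\sqrt c\,w,\qquad 2\widetilde w-\widetilde v\le c\chi .$$
In particular $w>0$. Since $N(u)/u^2$ decreases, $N(\widetilde w)\le cN(w)$. Consequently
$$1-e^{-2\widetilde w}(1+\widetilde v)=N(\widetilde w)+e^{-2\widetilde w}(2\widetilde w-\widetilde v)\le cN(w)+ce^{-2w}\chi=c\delta .$$
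This completes the proof. \qed

\section{{\bf Proof of Theorem \ref{main}}}

Fix $r$, and put $\rho=r^2$, $\delta_0=\delta(\rho)$, $P_0=P(\rho)$ and
$$K(z)=\sqrt{\kappa'(z)}=\frac{(1+z)^{1/2}}{(1-z)^{3/2}}=\sum_{n\ge0}K_nz^n .$$
For $h=\sum h_nz^n$ analytic in $\Delta$, let $\Lambda(h)=\sum K_nh_n\rho^n$. By Parseval's formula,
$$\Lambda(K)=\frac1{2\pi}I_1(\kappa',r).$$

\subsection{A factorization of the derivative}
For a sequence $a$, put $E_a(z)=\sum_{n\ \mathrm{even}}a_nz^n/n$ and
$$A_a=F_ae^{-E_a}=\exp\Big(2\sum_{n\ \mathrm{odd}}\frac{a_n}nz^n+\sum_{n\ \mathrm{even}}\frac{a_n}nz^n\Big),\qquad B_a=U_ae^{E_a}.$$
Then $f'=A_\xi B_\xi$. For $\mathbf1=(1,1,\dots)$ we have $e^{E_{\mathbf1}}=(1-z^2)^{-1/2}$, so that $A_{\mathbf1}=B_{\mathbf1}=K$.

The $n$-th Taylor coefficient of $A_a$, and likewise that of $B_a$, is a polynomial $\Pi(a)$ with nonnegative coefficients. As in the Lebedev--Milin inequalities \cite[Chapter 5]{D2}, the Cauchy--Schwarz inequality applied to its monomials gives
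$$|\Pi(\xi)|^2\le\Pi(\mathbf1)\Pi(\eta)=K_n\Pi(\eta).$$
Hence the mean squares of $A_\xi$ and $B_\xi$ on $|z|=r$ are at most $\Lambda(A_\eta)$ and $\Lambda(B_\eta)$. Choose $\beta>0$ with $\beta A_\eta(\rho)=\beta^{-1}B_\eta(\rho)$, and let
$$Q=\tfrac12(\beta A_\eta+\beta^{-1}B_\eta).$$
We obtain, using (\ref{FU}) for the last identity,
\begin{equation}\label{first}
\frac1{2\pi}I_1(f',r)\le\sqrt{\Lambda(A_\eta)\Lambda(B_\eta)}\le\Lambda(Q),\qquad Q(\rho)=\sqrt{1-\delta_0}\,K(\rho).
\end{equation}

\subsection{The functional $\Lambda$}
The formula $\frac1\pi\int_{-1}^1(1-s^2)^{-1/2}(1-sz)^{-1}ds=(1-z^2)^{-1/2}$ gives
$$(1-z)K(z)=\sqrt{\frac{1+z}{1-z}}=1+\frac z\pi\int_{-1}^1\sqrt{\frac{1+s}{1-s}}\,\frac{ds}{1-sz}.$$
Summing coefficients, we get
\begin{equation}\label{Kn}
K_n=1+\frac1\pi\int_{-1}^1(1-s^n)\frac{(1+s)^{1/2}}{(1-s)^{3/2}}\,ds ,
\end{equation}
and therefore
$$\Lambda(h)=h(\rho)+\int_{-\rho}^\rho\big(h(\rho)-h(x)\big)\,dm(x),\qquad dm(x)=\frac{(\rho+x)^{1/2}}{\pi(\rho-x)^{3/2}}\,dx .$$
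Thus, once $h(\rho)$ is fixed, an upper bound for $\Lambda(h)$ follows from a {\em lower} bound for $h$ on $(-\rho,\rho)$. This is the mechanism of Acz\'el's reversed Cauchy--Schwarz inequality \cite{Ac}, and it will allow us to eliminate $E_\eta$.

For $0<x<\rho$, the density of $m$ at $-x$ is $\mu(x)$ times its density at $x$, where
$$\mu(x)=\Big(\frac{\rho-x}{\rho+x}\Big)^2<1 .$$
Write $h^*(x)=h(x)+\mu(x)h(-x)$. The function $Q-\sqrt{1-\delta_0}\,K$ vanishes at $\rho$, so
\begin{equation}\label{diff}
\Lambda(Q)=\sqrt{1-\delta_0}\,\Lambda(K)+\int_0^\rho\big(\sqrt{1-\delta_0}\,K^*-Q^*\big)\,dm .
\end{equation}

\subsection{The pointwise estimate}
For $-\rho<x<\rho$ we define
$$b=b(x)=1-\frac{P_0}{P(x)}=\frac{2(\rho-x)}{(1+\rho)(1-x)},\qquad H(b)=\frac{1+b^2}{1-b}.$$
The function $b(x)$ decreases and takes values in $(0,1)$. The function $H$ increases from $1$ to $\infty$ on $(0,1)$.

\begin{lemma}\label{key}
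For $0<x<\rho$ we have $Q^*\ge K^*\sqrt{(1-\delta_0H(b))_+}$, where $u_+=\max\{u,0\}$.
\end{lemma}

\begin{proof}
We have $F_\eta^*>0$, and $U_\eta^*>0$ because $|U_\eta(-x)|\le U_\eta(x)$. Since $E_\eta$ is even, $A_\eta^*=F_\eta^*e^{-E_\eta}$ and $B_\eta^*=U_\eta^*e^{E_\eta}$. Hence
$$Q^*\ge\sqrt{F_\eta^*U_\eta^*}.$$
Take $\nu=\mu P^2/(1+\mu P^2)$ in Proposition \ref{fold}. From (\ref{FU}) and the convexity of the exponential,
$$U_\eta^*=\frac{1+\mu P^2}{P}(1+\widetilde v),\qquad F_\eta^*\ge\frac{1+\mu P^2}{(1-x)^2}\,e^{-2\widetilde w},\qquad K^*=(1+\mu P^2)K .$$
So $1+\widetilde v>0$, and Propositions \ref{fold} and \ref{mono} yield
\begin{equation}\label{mid}
1-\Big(\frac{Q^*}{K^*}\Big)^2\le\big[1+\mu P^{-2}(1-P^4)\big]\,\frac{\delta_0e^{-\sigma/2}}{1-b},\qquad\sigma=P^2-P_0^2 .
\end{equation}

To estimate the bracket, note that $\sqrt\mu=(P-P_0)/(1-PP_0)$. Thus
$$u:=\frac{\sqrt\mu}P=\frac b{1-PP_0}\ge b ,$$
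and
$$u^2(1-P^4)-b^2=u^2\big[2PP_0(1-PP_0)-P^2\sigma\big]=u\big[2PP_0b-P^2u\sigma\big].$$
Since $\sigma=P^2b(2-b)$, we have $2PP_0b=2P^2b(1-b)\le\sigma(1-b/2)$. Also $P^2u\ge PP_0u=u-b$. It follows that
$$u^2(1-P^4)-b^2\le\sigma u(1-u+b/2)\le\sigma u(1-u/2)\le\sigma/2 .$$
So the bracket in (\ref{mid}) is at most $1+b^2+\sigma/2\le(1+b^2)e^{\sigma/2}$, and the right side of (\ref{mid}) is at most $\delta_0H(b)$.
\end{proof}

\subsection{Comparison of measures}

\begin{lemma}\label{meas}
On $(-\rho,\rho)$ we have
$$K\,dm\le\frac{\Lambda(K)}\pi\,\frac{1-b}{b^{3/2}}\,|db| .$$
Moreover,
$$\frac{1-b}{b^{3/2}}<\frac{H'(b)}{H(b)(H(b)-1)^{3/2}},\qquad0<b<1 .$$
\end{lemma}

\begin{proof}
We have
$$1-b=P_0\frac{1+x}{1-x},\qquad|db|=\frac{2P_0\,dx}{(1-x)^2},\qquad1-PP_0=\frac{2(\rho+x)}{(1+\rho)(1+x)},$$
and substitution gives
$$K\,dm=\frac{1+\rho}{\pi(1-\rho)^2}\sqrt{1-PP_0}\;\frac{1-b}{b^{3/2}}\,|db| .$$
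On $|z|=r$,
$$|\kappa'(z)|\ge\frac1{|1-z|^2}\operatorname{Re}\frac{1+z}{1-z}=\frac{1-\rho}{|1-z|^4}.$$
Taking means, we get $\Lambda(K)\ge(1+\rho)/(1-\rho)^2$. This proves the first assertion.

Since $H'=(1+2b-b^2)/(1-b)^2$ and $H-1=b(1+b)/(1-b)$, the second assertion is equivalent to the positivity of
\begin{multline*}
(1+2b-b^2)^2-(1+b^2)^2(1+b)^3(1-b)\\
=b\,(2-6b^2+b^3+2b^4+2b^5+2b^6+b^7).
\end{multline*}
By the inequality of arithmetic and geometric means, the last five terms in the parentheses add up to at least $8b^5$, and
$$2+8b^5=\tfrac23+\tfrac23+\tfrac23+4b^5+4b^5\ge5\big(\tfrac{128}{27}\big)^{1/5}b^2>6b^2 .$$
The lemma follows.
\end{proof}

\begin{lemma}\label{abel}
Let $G(h)=\sqrt{1-\delta_0}-\sqrt{(1-\delta_0h)_+}$ for $h\ge1$. Then
$$\frac1\pi\int_1^\infty\frac{G(h)\,dh}{h(h-1)^{3/2}}=1-\sqrt{1-\delta_0}.$$
\end{lemma}

\begin{proof}
We may assume $\delta_0>0$. Put $a=\delta_0/(1-\delta_0)$ and $h=1+t$. The integral, divided by $\sqrt{1-\delta_0}$, equals
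$$\int_0^\infty\frac{1-\sqrt{(1-at)_+}}{t^{3/2}}\,dt-\int_0^\infty\frac{dt}{(1+t)\sqrt t}+\int_0^{1/a}\frac{\sqrt{1-at}}{(1+t)\sqrt t}\,dt .$$
The first integral is $\pi\sqrt a$, by integration by parts. The second is $\pi$. The third is $\pi(\sqrt{1+a}-\sqrt a)$, by the substitution $at=\sin^2\varphi$. The total is $\pi(\sqrt{1+a}-1)$, and $1+a=1/(1-\delta_0)$.
\end{proof}

\subsection{End of the proof}
The function $G$ is nonnegative and nondecreasing, and $b(|x|)\le b(x)$. By Lemmas \ref{key}, \ref{meas} and \ref{abel}, the integral in (\ref{diff}) is at most
\begin{align*}
\int_0^\rho G(H(b))K^*\,dm&=\int_{-\rho}^\rho G\big(H(b(|x|))\big)K\,dm\le\int_{-\rho}^\rho G\big(H(b(x))\big)K\,dm\\
&\le\frac{\Lambda(K)}\pi\int_0^1G(H(b))\frac{1-b}{b^{3/2}}\,db\\
&\le\frac{\Lambda(K)}\pi\int_1^\infty\frac{G(h)\,dh}{h(h-1)^{3/2}}=\big(1-\sqrt{1-\delta_0}\big)\Lambda(K).
\end{align*}
Hence $\Lambda(Q)\le\Lambda(K)$, and (\ref{first}) gives $I_1(f',r)\le I_1(\kappa',r)$.

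If $\delta_0>0$, then $G>0$ on $(1,\infty)$, and the last inequality in the display is strict. So equality in the theorem forces $\delta_0=0$. By Proposition \ref{mono}, $\delta$ then vanishes on $(0,\rho)$. Since $\delta'(0)=4(1-|\gamma_1|^2)$, the second Taylor coefficient $2\gamma_1$ of $f$ has modulus $2$. By Bieberbach's theorem, $f$ is a rotation of $\kappa$. Theorem \ref{main} is proved. \qed

\section{{\bf Proof of Theorem \ref{second}}}

\subsection{The example}
We work in the upper half-plane $\mathbb U$, with $z=x+iy$, and put
$$e[\Psi,\phi]=\frac1\pi\Big(\frac{32}{27}\,y^4|\Psi|^2-|\phi|^2\Big).$$
It suffices to find a univalent function $F$ and a square integrable analytic function $\phi$ in $\mathbb U$ with
\begin{equation}\label{goal}
\iint_{\mathbb U}e[S_F\phi,\phi]\,dxdy>0 .
\end{equation}
Indeed, let $T$ be a M\"obius map of $\Delta$ onto $\mathbb U$. Since $2\operatorname{Im}T=|T'|(1-|z|^2)$, (\ref{goal}) says that $F\circ T$ and $(\phi\circ T)T'$ violate (\ref{mult}) for $\alpha=2$. By Fatou's lemma the violation persists for $f(z)=F(T(rz))$ when $r$ is close to $1$. By dominated convergence it then persists for all $\alpha>2$ close to $2$.

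Our example is a Koebe-type map whose slit carries a short side branch. Let $g(z)=\sqrt{z^2-1}$ map $\mathbb U$ onto $\mathbb U\setminus(0,i]$. For $R\ge4$, let
$$F(z)=\bigg(\frac{g(z)-\sqrt{R^2-1}}{g(z)+\sqrt{R^2-1}}\bigg)^2 .$$
Then $F$ is univalent in $\mathbb U$, and the chain rule gives $S_F=S_0+S_1+S_2$, where
$$S_0=\frac{-6R^2}{(R^2-z^2)^2},\qquad S_1=S_g=\frac{3(2z^2-1)}{2z^2(z^2-1)^2},\qquad S_2=\frac{-6}{(R^2-z^2)(z^2-1)}.$$
We take
$$\phi=\phi_0+\psi,\qquad\phi_0=\frac{R^2}{R^2-z^2},\qquad\psi=\frac{-2}{z(z+i)}.$$

At each point $a\in\{0,R,-R\}$, the function $\phi$ has a simple pole and $S_F\sim-\frac32(z-a)^{-2}$. So, for $z=a+se^{i\theta}$,
\begin{equation}\label{loc}
e[S_F\phi,\phi]=C(a)\big(\tfrac83\sin^4\theta-1\big)s^{-2}+O(s^{-1}).
\end{equation}
The leading term has mean zero over $0<\theta<\pi$. Hence the principal value
$$\mathcal E_R=\mathrm{p.v.}\iint_{\mathbb U}e[S_F\phi,\phi]\,dxdy,$$
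defined by removing shrinking half-disks about these points, exists.

The function $k=z(z^2-R^2)/(z+i)^3$ is bounded and has no zeros in $\mathbb U$, and $\phi k^\varepsilon$ is square integrable for $0<\varepsilon<1$. Near $a$ we have $|k|^{2\varepsilon}=(|k'(a)|s)^{2\varepsilon}(1+O(s))$, uniformly in $\varepsilon$. By (\ref{loc}), the integral (\ref{goal}) for $\phi k^\varepsilon$ tends to $\mathcal E_R$ as $\varepsilon\to0$. It remains to show that $\mathcal E_R>0$ for large $R$.

\subsection{Two computations}
Put $\Psi=S_1(1+\psi)$ and $\mathcal E_*=\mathrm{p.v.}\iint_{\mathbb U}e[\Psi,\psi]\,dxdy$, the principal value being taken at $0$.

\begin{lemma}\label{limit}
$\mathcal E_R\to\mathcal E_*-\frac83$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Write $S_F\phi=S_0\phi_0+\Psi_R$, where $\Psi_R=S_0\psi+(S_1+S_2)\phi$. Let $\zeta=(R+z)/(R-z)$ and $\theta=\arg\zeta$. Then
$$\tfrac{32}{27}y^4|S_0|^2=\tfrac83\sin^4\theta,\qquad\phi_0\,dz=\tfrac R2\,d\zeta/\zeta,$$
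and so
\begin{multline*}
e[S_F\phi,\phi]=\frac1\pi\Big(\frac83\sin^4\theta-1\Big)|\phi_0|^2\\
+\frac2\pi\operatorname{Re}\Big[\Big(\frac83\sin^4\theta\,\frac{\Psi_R}{S_0}-\psi\Big)\overline{\phi_0}\Big]+e[\Psi_R,\psi].
\end{multline*}
In polar coordinates for $\zeta$, the first term is seen to have principal value zero.

The second term is absolutely integrable. The functions $\Psi_R/S_0$ and $\psi$ are analytic in $\mathbb U$ and at $\pm R$. Hence their integrals along the arc $\arg\zeta=\theta$ from $-R$ to $R$ do not depend on $\theta$. Using the same polar coordinates, we find that the second term contributes
$$R\operatorname{Re}\int_{-R}^R\frac{(S_1+S_2)\phi}{S_0}\,dz,$$
taken along the upper semicircle. With $z=Ru$, this tends to
$$\int_{-1}^1\Big(\frac1{u^2}-\frac{1-u^2}{2u^4}\Big)du=-\frac83,$$
again along the upper semicircle.

Finally, $\Psi_R-\Psi=S_0\psi+S_1(\phi_0-1)+S_2\phi$. We have $y/|R^2-z^2|\le C|z|(R+|z|)^{-2}$. Considering $|z|\le2$ and $|z|\ge2$ separately, we obtain
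$$y^2|\Psi_R-\Psi|\le\frac C{(R+|z|)^2},\qquad y^2|\Psi|\le\frac C{|z|(1+|z|)},$$
with an absolute constant $C$. Thus $e[\Psi_R,\psi]-e[\Psi,\psi]\to0$ in $L^1(\mathbb U)$.
\end{proof}

\begin{lemma}\label{value}
$\mathcal E_*=(47+\pi-26\log2)/12$.
\end{lemma}

\begin{proof}
Partial fractions give
$$\psi(z)=2\int_0^\infty(1-e^{-t})e^{izt}\,dt,\qquad\Psi(z)=\frac34\int_0^\infty M(t)e^{izt}\,dt,$$
where $M(t)=2t^2-2t+4-(t+1)\sin t-\cos t-3e^{-t}$. Put
$$V(t)=M(t)^2-4t^4(1-e^{-t})^2 .$$
This is $O(t^6)$ at $0$ and $O(t^3)$ at $\infty$. By Plancherel's theorem on horizontal lines,
\begin{equation}\label{planch}
\frac1\pi\iint_{y>\varepsilon}\Big(\frac{32}{27}(y-\varepsilon)^4|\Psi|^2-|\psi|^2\Big)dxdy=\int_0^\infty V(t)e^{-2\varepsilon t}\frac{dt}{t^5}.
\end{equation}

We let $\varepsilon\to0$. In the half-disk $s=|z|<1$, separate the leading terms $9s^{-6}$ of $|\Psi|^2$ and $4s^{-2}$ of $|\psi|^2$. The rest of the left side tends to $\mathcal E_*$ by dominated convergence. Since $\int_1^X(1-1/s)^4\,ds/s=\log X-\frac{25}{12}+o(1)$, the contribution of the leading terms tends to
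$$\frac4\pi\int_0^\pi\Big[\Big(\frac83\sin^4\theta-1\Big)\log\sin\theta-\frac{25}{12}\cdot\frac83\sin^4\theta\Big]d\theta=4\Big(\frac7{12}-\frac{25}{12}\Big)=-6 .$$
So (\ref{planch}) gives $\mathcal E_*=6+\int_0^\infty V(t)t^{-5}\,dt$.

For $\operatorname{Re}c\ge0$, $c\ne0$, integration by parts shows that, up to negative powers of $\varepsilon$ and $o(1)$,
$$\int_\varepsilon^\infty\frac{e^{-ct}}{t^{j+1}}\,dt=\frac{(-c)^j}{j!}\Big(\sum_{l=1}^j\frac1l-\log c-\gamma-\log\varepsilon\Big),$$
where $\gamma$ is Euler's constant. We expand $V$. Since its integral converges, the negative powers of $\varepsilon$ and the multiples of $\gamma+\log\varepsilon$ cancel and may be dropped. The polynomial part of $V$ has degree $3$ and so contributes nothing. The remaining parts are as follows.
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l}
\text{part of }V&\text{contribution}\\\hline
-(4t^3+4t+8)\sin t-(4t^2-4t+8)\cos t&-\frac{17}{36}+\frac\pi6\\
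(t+1)\sin2t-\frac12(t^2+2t)\cos2t&-\frac{17}{18}-\frac\pi3+\frac13\log2\\
(8t^4-12t^2+12t-24)e^{-t}&-\frac{59}4\\
6\big((t+1)\sin t+\cos t\big)e^{-t}&\frac{19}{12}+\frac\pi4-\frac12\log2\\
(9-4t^4)e^{-2t}&\frac{25}2-2\log2
\end{array}$$
Their sum is $(-25+\pi-26\log2)/12$, which proves the lemma.
\end{proof}

By Lemmas \ref{limit} and \ref{value},
$$\lim_{R\to\infty}\mathcal E_R=\frac{15+\pi-26\log2}{12}.$$
This is positive, since $26\log2<18.03$ and $15+\pi>18.14$. Theorem \ref{second} is proved. \qed

\section{{\bf Final remarks}}

We have proved (\ref{sharp}) only for $t=1$. The factorization in Section 3 has an analogue for $1\le t\le2$, with H\"older's inequality in place of the Cauchy--Schwarz inequality. However, the coefficients of $(\kappa')^{t/2}$ grow like $n^{3t/2-1}$, so for $t>4/3$ they have no representation of the form (\ref{Kn}) with a positive measure. Our argument gives no information for negative $t$. In particular we do not know whether (\ref{sharp}) holds for $t=-2$, which would be the exact form of the Brennan conjecture.

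The domain in Theorem \ref{second} has an analytic boundary. Hence the hypothesis of Shimorin's criterion, as it is used in \cite{J1}, fails for some quasidisks, although the Brennan conjecture is true. We do not know whether (\ref{mult}) holds for all univalent functions when $\alpha$ is sufficiently large.

\end{document}
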